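\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\cstar}{\ensuremath{\mathrm{C}^*}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{cori}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{questione}{Question}
\numberwithin{equation}{section}
\renewcommand{\theequation}{e\thesection.\arabic{equation}}

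\title{Comparison in crossed products by non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that non-amenability of the acting group is a source of regularity for reduced crossed products.
Let $\Gamma$ be any countable non-amenable group acting on a separable unital simple \cstar-algebra $A$ whose Cuntz semigroup contains an invariant scale.
If $A\rtimes_r\Gamma$ is simple, then it is pure, and it is either purely infinite or has strict comparison by traces and stable rank one.
Neither $\Gamma$ nor $A$ has to be exact, and $A$ need not have strict comparison.
Invariant scales exist for all actions on pure \cstar-algebras, and for all actions on the non-classifiable algebras of Villadsen and Toms.
It follows that every simple reduced crossed product of a unital classifiable \cstar-algebra by a countable group is pure.
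Simplicity cannot be omitted: we give an action on the Jiang--Su algebra whose reduced crossed product is not pure.
The method is modelled on the proof of equivariant property (SI), with a boundary action and a Gaussian matrix taking over the role of F{\o}lner sets.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper concerns the regularity of simple \cstar-algebras that arise as reduced crossed products.
For amenable groups, much of our understanding rests on Matui--Sato's property (SI) \cite{MS12,MS14}, which converts tracial information into information in norm.
Extending work of Sato \cite{Sato}, Szab\'o \cite{Sza21} proved the equivariant version of this property for all actions of countable amenable groups on non-elementary separable simple nuclear \cstar-algebras with very weak comparison.
We now know that every action of a countable amenable group on a unital classifiable\footnote{Here this means separable, simple, nuclear and $\CZ$-stable, where $\CZ$ is the Jiang--Su algebra. The UCT is not needed.} \cstar-algebra is equivariantly $\CZ$-stable \cite{Sza18,OAI}.
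Gardella \cite{Gar} has extended this to amenable actions of arbitrary countable groups.
In all these cases the crossed product is $\CZ$-stable.

For non-amenable actions, $\CZ$-stability is too much to ask, as the Bernoulli shift of a free group on $\CZ$ shows.
The appropriate substitute is Winter's notion of pureness \cite{Win,APTV}, which combines comparison and divisibility in the Cuntz semigroup.
Strict comparison is known for many reduced group \cstar-algebras by work of Amrutam--Gao--Kunnawalkam Elayavalli--Patchell \cite{AGKP} and Ozawa \cite{Oza}.
Crossed products have been more resistant; see the introduction of \cite{BGK}.
The available results concern particular classes of groups or of actions \cite{BGK,Bell,Ohs,FKOP,ABMPS}.
Elliott--Li--Niu--Wang \cite{ELNW} have shown that crossed products by infinite amenable groups can be regular even when the coefficient algebra has positive finite radius of comparison.
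The following basic problem is left open by these works.

\begin{questione}
Let a countable group $\Gamma$ act on a unital classifiable \cstar-algebra $A$.
Is $A\rtimes_r\Gamma$ pure?
If it is simple and finite, does it have strict comparison and stable rank one?
\end{questione}

We show that the answer to both parts is yes when the crossed product is simple, and that the answer to the first part is no in general.
For non-amenable groups the positive result needs very little from $A$.
We only ask for a \emph{scale}, which is an additive family $(s(t))_{t>0}$ of invariant elements of $\Cu(A)$ such that every non-zero element dominates some $s(t)$; see Definition~\ref{def:scale}.
One may think of $s(t)$ as a trivial bundle of rank $t$.
The main result is the following.

\begin{theoremi}\label{thm:A}
Let $\Gamma$ be a countable non-amenable group, and let $\alpha:\Gamma\curvearrowright A$ be an action on a separable unital simple \cstar-algebra that admits a scale.
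Suppose that $B=A\rtimes_r\Gamma$ is simple.
Then $B$ is pure.
If $A$ has an invariant tracial state, then $B$ has strict comparison by traces and stable rank one.
Otherwise $B$ is purely infinite.
\end{theoremi}

Recall that $B$ is simple whenever $\alpha$ is outer \cite{Kis}, and whenever $\Gamma$ is \cstar-simple \cite{BKKO}.
Non-amenability is the only condition on the group; in particular it may be non-exact.
The traces of $A$ and the induced action on them are arbitrary.

Every action on a simple pure algebra admits a scale.
Together with the amenable case, this gives the positive answer to the question.

\begin{cori}\label{cor:B}
Let a countable group $\Gamma$ act on a separable unital simple \cstar-algebra $A$ so that $A\rtimes_r\Gamma$ is simple.
Suppose that $A$ is classifiable, or that $A$ is pure and $\Gamma$ is non-amenable.
Then $A\rtimes_r\Gamma$ is pure, and it is either purely infinite or has strict comparison by traces and stable rank one.
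\end{cori}

Scales also exist in algebras that are far from regular, so a non-amenable group can create comparison.

\begin{cori}\label{cor:C}
Let $A$ be one of the simple Villadsen algebras described in Remark~\ref{rem:villadsen}, such as the examples without strict comparison from \cite{Vil,Toms}.
Then every simple reduced crossed product of $A$ by a countable non-amenable group is pure.
This holds whatever the radius of comparison of $A$ is.
\end{cori}

Finally, simplicity of the crossed product is essential, in contrast with the amenable case.

\begin{theoremi}\label{thm:D}
There is a finitely generated group $\Gamma$ and an action $\Gamma\curvearrowright\CZ$ such that $\CZ\rtimes_r\Gamma$ is not pure.
\end{theoremi}

Let us describe the method.
The proof of \cite[Theorem 4.2]{Sza21} has two steps.
First, excision of pure states is combined with Kishimoto's theorem to produce a small element whose translates are mutually orthogonal, the inner automorphisms being treated separately.
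Second, these translates are added up with $\ell^2$-weights over a F{\o}lner set.
We use the first step to fit a small piece of the scale under any given positive element of $B$.
In the second step we also form an $\ell^2$-sum of translates.
Since there are no F{\o}lner sets, we sum over group elements that contract a boundary $X$ of $\Gamma$ into prescribed open sets, and the orthogonality is now witnessed in $X$.
At each point of $X$ a small proportion of the summands misbehaves.
We therefore replace the constant weights by a Gaussian matrix, whose range has little mass on \emph{every} small set of coordinates.
Functions on $X$ commute with $A$, so this is a statement about scalar matrices, and this is why no exactness is needed.
The outcome is a form of very weak comparison for $B$, which an elementary induction upgrades to strict comparison.

We treat only unital algebras.
The algebra $A=\mathbb C$ admits no scale, so our results do not decide whether all \cstar-simple groups are \cstar-selfless \cite[Problem XCI]{STW}.

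\section{Preliminaries}

\begin{notation}
Throughout, $\Gamma$ is a countable discrete group, and $\lambda_g$ denotes the canonical unitaries in a reduced crossed product.
Let $B$ be a unital \cstar-algebra.
We write $T(B)$ for its set of tracial states, extend each $\tau\in T(B)$ to $B\otimes\CK$ as $\tau\otimes\operatorname{Tr}$, and write $d_\tau$ for the associated dimension function.
We identify $B$ and its matrix algebras with corners of $B\otimes\CK$.
The symbols $\precsim$ and $\ll$ denote Cuntz subequivalence and compact containment in $\Cu(B)$, and $\her(c)$ is the hereditary subalgebra generated by $c\geq0$.
For $\eps>0$, let $f_\eps$ be the continuous function that is $0$ on $[0,\eps]$, is $1$ on $[2\eps,\infty)$, and is affine in between.
\end{notation}

We will use the following standard facts about positive elements; see \cite[Section 2]{KR}, \cite[Section 7]{RW} and \cite[Section 2]{Thi20}.
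\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=*]
\item\label{C1} One has $a+b\precsim a\oplus b$. If $a-\eps\leq b$, then $(a-\eps)_+\precsim b$.
\item\label{C2} If $a\precsim b$ and $\eps>0$, then there is $w$ with $w^*w=f_\eps(a)$ and $ww^*\in\her(b)$.
\item\label{C3} If $x'\ll x\leq[c]$, then there are $a\in\her(c)_+$ and $\eps>0$ with $[a]\leq x$ and $x'\leq[(a-2\eps)_+]$.
\item\label{C4} If $a\precsim b$ and $\eps>0$, then there is $z\geq0$ with $(a-\eps)_+\oplus z\precsim b\precsim a\oplus z$.
\end{enumerate}

\begin{definition}
A \cstar-algebra $B$ is \emph{pure} if $\Cu(B)$ is almost unperforated and almost divisible.
The first condition means that $(k+1)x\leq ky$ implies $x\leq y$.
The second means that for $x'\ll x$ and $k\geq1$ there is $y$ with $ky\leq x$ and $x'\leq(k+1)y$.

A unital simple \cstar-algebra $B$ with $T(B)\neq\emptyset$ has \emph{strict comparison by traces} if $a\precsim b$ holds for all $a,b\in(B\otimes\CK)_+$ that satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$.
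\end{definition}

\begin{theorem}\label{thm:known}
Let $B$ be a separable unital simple infinite-dimensional \cstar-algebra with $T(B)\neq\emptyset$ and strict comparison by traces.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(Thiel \cite{Thi26})} $B$ is pure.
\item \textup{(Lin \cite{Lin})} Being simple, stably finite and pure, $B$ has stable rank one.
\item \textup{(Robert \cite{Rob})} If $B$ has a unique tracial state, then $B$ is selfless.
\end{enumerate}
\end{theorem}

\section{Scales and very weak comparison}

\begin{definition}\label{def:scale}
Let $\alpha:\Gamma\curvearrowright A$ be an action on a unital \cstar-algebra.
A \emph{scale} for $\alpha$ is a map $s:(0,\infty)\to\Cu(A)\setminus\{0\}$ with the following properties.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
\item\label{S1} $s(t+t')=s(t)+s(t')$, $s(t)\ll s(t')$ for $t<t'$, and $s(1)\leq[1_A]$.
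\item\label{S2} Each $s(t)$ is fixed by the action induced by $\alpha$ on $\Cu(A)$.
\item\label{S3} For every non-zero $a\in A_+$ there is $t>0$ with $s(t)\leq[a]$.
\end{enumerate}
\end{definition}

Note that \ref{S1} rules out $A=M_n$.

\begin{proposition}\label{prop:scales}
Let $A$ be a separable unital simple \cstar-algebra.
Every action on $A$ admits a scale in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $A$ is pure.
\item $A$ has stable rank one, $K_0(A)$ is torsion-free, and there is a unital infinite-dimensional UHF subalgebra $D\subseteq A$ such that every non-zero element of $A_+$ Cuntz-dominates a non-zero projection of $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i): If $A$ is purely infinite, then $\Cu(A)=\{0,\infty\}$ and we set $s(t)=\infty$.
Otherwise $A$ is stably finite, and its set $QT(A)$ of normalized quasitraces is non-empty and compact.
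Taking ranks then gives an additive order isomorphism from the non-zero soft elements of $\Cu(A)$ onto the lower semi-continuous affine functions $QT(A)\to(0,\infty]$.
Moreover, a pointwise strict inequality of ranks implies an inequality in $\Cu(A)$; see \cite[Section 2]{Thi20} and \cite{Ror}.

Let $s(t)$ be the soft element of constant rank $t/2$.
Then $s$ is additive and $s(1)\leq[1_A]$.
Automorphisms preserve softness and constant ranks, which gives \ref{S2}.
The rank of a non-zero element is bounded below by a positive constant, which gives \ref{S3}.
Let $t<t'$, and write $s(t')$ as the supremum of a $\ll$-increasing sequence $x_i$.
By compactness, some $x_i$ has rank greater than $t/2$ everywhere.
Hence $s(t)\leq x_i\ll s(t')$.

(ii): Let $s$ be the image in $\Cu(A)$ of the map constructed in (i) for $D$.
Then \ref{S1} and \ref{S3} hold.
Each $s(t)$ is the supremum of an increasing sequence of classes of projections $q\in D\otimes\CK$.
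Such a projection satisfies $N[q]=k[1_A]$ in $K_0(A)$ for some integers $N\geq1$ and $k\geq0$.
As $K_0(A)$ is torsion-free, every automorphism of $A$ fixes the $K_0$-class of $q$.
By cancellation it also fixes the Cuntz class of $q$, and \ref{S2} follows.
\end{proof}

\begin{remark}\label{rem:villadsen}
Let $Y$ be a compact metrizable space that is contractible or a product of $2$-spheres.
Consider a simple infinite-dimensional unital inductive limit $A=\varinjlim M_{d_n}(C(Y^{k_n}))$ whose connecting maps are block diagonal, the blocks being given by coordinate projections and point evaluations.
Assume that the evaluation points are dense, in the sense that every non-zero element of a building block is eventually mapped to an element with a non-zero constant diagonal block.
This is how simplicity is arranged in \cite{Vil,Toms}.
Then $K_0(A)$ is torsion-free, and $A$ has stable rank one by \cite{EHT}.
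The constant matrices generate a UHF algebra $D$.
A non-zero element of $A_+$ Cuntz-dominates a non-zero positive element of some building block, and hence a non-zero constant projection.
So Proposition~\ref{prop:scales}(ii) applies to $A$.
\end{remark}

Very weak comparison \cite[Remark 2.6]{MS12}, \cite[Section 1]{Sza21} asks that all elements of sufficiently small rank lie below all elements of rank at least $\delta$.
We show next that one such small element for each $\delta$ already forces strict comparison.
This is in the spirit of the dimension reduction results in \cite{APTV}.

\begin{proposition}\label{prop:greedy}
Let $B$ be a unital simple \cstar-algebra with $T(B)\neq\emptyset$.
Suppose that for every $\delta>0$ there is a non-zero $h\in B_+$ such that $h\precsim z$ whenever $z\in(B\otimes\CK)_+$ satisfies $d_\tau(z)\geq\delta$ for all $\tau\in T(B)$.
Then $B$ has strict comparison by traces.
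\end{proposition}
\begin{proof}
Let $d_\tau(a_0)<d_\tau(b)$ for all $\tau\in T(B)$, and let $\eps>0$.
It suffices to show $(a_0-2\eps)_+\precsim b$.
The function $\tau\mapsto d_\tau(b)-\tau(f_\eps(a_0))$ is lower semi-continuous and strictly positive, so it is bounded below by some $\delta>0$.
The element $(a_0-2\eps)_+$ is Cuntz equivalent to some $a\in M_p(B)_+$, and
\[
d_\tau(a)+\delta\leq d_\tau(b),\quad\tau\in T(B).
\]
Choose $h$ for this $\delta$.
By simplicity, $1_p=\sum_{i=1}^N r_i^*hr_i$ for some rows $r_i\in M_{1\times p}(B)$.
Set $c_i=a^{1/2}r_i^*hr_ia^{1/2}$ and $a^{(i)}=c_1+\dots+c_i$.
Then $c_i\precsim h$ and $0=a^{(0)}\leq a^{(i)}\leq a^{(N)}=a$.

We show $a^{(i)}\precsim b$ by induction.
Suppose that this holds for some $i<N$, and let $\eta>0$.
By \ref{C4} there is $z$ with $(a^{(i)}-\eta)_+\oplus z\precsim b\precsim a^{(i)}\oplus z$.
As $a^{(i)}\leq a$, we have $d_\tau(z)\geq d_\tau(b)-d_\tau(a)\geq\delta$ for all $\tau$.
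Thus $c_{i+1}\precsim h\precsim z$, and so $(a^{(i)}-\eta)_+\oplus c_{i+1}\precsim b$.
Letting $\eta\to0$ and using \ref{C1}, we get $a^{(i+1)}\precsim a^{(i)}\oplus c_{i+1}\precsim b$.
\end{proof}

\section{Excision in the crossed product}

\begin{proposition}[{\cite[Proposition 2.1]{Sato}; see \cite[Proposition 4.1]{Sza21}}]\label{prop:sato}
Given countably many outer automorphisms of a separable simple \cstar-algebra $A$, there is a sequence of positive contractions $b_i\in A$ such that $\|[b_i,a]\|\to0$ and $\|b_ia\|\to\|a\|$ for all $a\in A$, and $\|b_i\theta(b_i)\|\to0$ for each of the given automorphisms $\theta$.
\end{proposition}

\begin{lemma}\label{lem:excision}
Let $\alpha:\Gamma\curvearrowright A$ be an action on a separable unital simple infinite-dimensional \cstar-algebra.
Let $\CF\subset A\rtimes_r\Gamma$ be finite, $n\geq1$ and $\eta>0$.
Then there are contractions $s_1,\dots,s_n\in A$ with $\|s_1\|>1-\eta$ and
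\[
\|s_k^*xs_l-\delta_{k,l}\,s_1^*xs_1\|<\eta,\quad x\in\CF,\ k,l\leq n.
\]
\end{lemma}
\begin{proof}
By linearity and density, we may assume that $\CF$ consists of elements of the form $a\lambda_g$ with $a\in A$.
Let $\Lambda\subseteq\Gamma$ be the subgroup of those $g$ for which $\alpha_g$ is inner.
For $g\in\Lambda$, choose a unitary $u_g\in A$ implementing $\alpha_g$.
Then the unitary $\mu_g=u_g^*\lambda_g$ commutes with $A$.
Set
\[
\mathcal G=\{au_g\mid a\lambda_g\in\CF,\ g\in\Lambda\}\subset A.
\]

Fix a pure state $\psi$ on $A$, with GNS representation $\pi$ and cyclic vector $\xi$.
The image $\pi(A)$ contains no non-zero compact operator.
By Glimm's lemma \cite[Section 1.4]{BO}, $\psi$ is the limit of the vector states of an orthonormal sequence.
This sequence is weakly null, so we can select unit vectors $\xi_1,\dots,\xi_n$ from it with
\[
|\langle\pi(y)\xi_l,\xi_k\rangle-\delta_{k,l}\psi(y)|<\eta/4,\quad y\in\mathcal G.
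\]
By Kadison's transitivity theorem there are unitaries $w_k\in A$ with $\pi(w_k)\xi=\xi_k$.
We excise $\psi$ on the elements $w_k^*yw_l$; see \cite{AAP}.
This gives $c\in A_+$ of norm one with
\begin{equation}\label{eq:excise}
\|cw_k^*yw_lc-\delta_{k,l}\psi(y)c^2\|<\eta/2,\quad y\in\mathcal G,\ k,l\leq n.
\end{equation}

Apply Proposition~\ref{prop:sato} to the automorphisms $\alpha_g$ with $g\notin\Lambda$, and set $s_k=w_kcb_i$ for a large index $i$.
Then $\|s_1\|=\|cb_i\|\to1$ as $i\to\infty$.
Let $x=a\lambda_g\in\CF$.
If $g\in\Lambda$, then $s_k^*xs_l=s_k^*(au_g)s_l\,\mu_g$, and the desired inequality follows from \eqref{eq:excise} for every $i$.
If $g\notin\Lambda$, then
\[
s_k^*xs_l=b_i\cdot cw_k^*a\,\alpha_g(w_lc)\cdot\alpha_g(b_i)\lambda_g .
\]
This tends to zero for all $k,l$, because $(b_i)$ is central and $b_i\alpha_g(b_i)\to0$.
\end{proof}

\begin{corollary}\label{cor:small}
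Let $\alpha$ be as in Lemma~\ref{lem:excision}, and suppose that $B=A\rtimes_r\Gamma$ is simple.
Then for every non-zero $z\in(B\otimes\CK)_+$ there is a non-zero $a\in A_+$ with $a\precsim z$.
\end{corollary}
\begin{proof}
Passing to a non-zero diagonal entry, we may assume $z\in B$.
Choose $y_1,\dots,y_n\in B$ with $\sum_ky_k^*zy_k=1$.
Apply Lemma~\ref{lem:excision} to the elements $y_k^*zy_l$ with $\eta=1/(4n^2)$, and set $v=\sum_ky_ks_k$.
Then $\|v^*zv-s_1^*s_1\|\leq1/4$ and $\|s_1^*s_1\|>1/4$.
By \ref{C1}, the element $a=(s_1^*s_1-1/4)_+$ is as required.
\end{proof}

The next lemma spreads such a small element evenly over $z$.
It is a variant of the Haagerup--Zsid\'o theorem on the Dixmier property \cite{HZ}.

\begin{lemma}\label{lem:dixmier}
Let $C$ be a \cstar-algebra, $f\in C_+$ and $\gamma>0$.
Suppose that there is $w\in C$ with $w^*w=f^2$ and $fw=0$, and that the supremum of $\sigma(f)$ over all tracial states $\sigma$ on $C$ is less than $\gamma$.\footnote{The latter condition is vacuous if $C$ has no tracial state.}
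Then there are unitaries $u_1,\dots,u_n\in1+C$ with $\|\frac1n\sum_ku_kfu_k^*\|<\gamma$.
\end{lemma}
\begin{proof}
Write $C^{**}=M_1\oplus M_2$ with $M_1$ finite and $M_2$ properly infinite, and accordingly $f=f_1\oplus f_2$.
Normal tracial states on $M_1$ restrict to tracial states on $C$, so the center-valued trace of $f_1$ has norm less than $\gamma$.
By Dixmier's approximation theorem, the same holds for some convex combination of unitary conjugates of $f_1$.

The support projection $p$ of $f_2$ is equivalent to a subprojection of $1-p$ in $M_2$.
Hence $1-p$ is properly infinite, and it dominates infinitely many mutually orthogonal projections equivalent to $p$.
Each of them is unitarily conjugate to $p$.
So there are convex combinations of unitary conjugates of $f_2$ with arbitrarily small norm.
Combining the two summands, some convex combination of unitary conjugates of $f$ in $C^{**}$ has norm less than $\gamma$.

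By Kaplansky's density theorem, this element lies in the weak-$*$ closure of the convex hull $\mathcal D\subset C$ of $\{ufu^*\mid u\in1+C\text{ unitary}\}$.
By the Hahn--Banach theorem, $\mathcal D$ itself meets the open ball of radius $\gamma$.
It remains to approximate the weights by rational numbers.
\end{proof}

\section{Averaging over the boundary}

A \emph{$\Gamma$-boundary} is a compact Hausdorff $\Gamma$-space $X$ such that the weak-$*$ closure of the orbit of every probability measure on $X$ contains all point masses.
Every non-amenable group has a boundary with more than one point \cite{Gla,KK}.
Such a boundary carries no invariant probability measure, and so it is infinite.
The following consequence is familiar from the theory of Powers averaging; compare \cite{BKKO,Haa}.

\begin{lemma}\label{lem:boundary}
Let $X$ be a $\Gamma$-boundary, $U\subseteq X$ a non-empty open set and $\eps>0$.
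Then there are $t_1,\dots,t_m\in\Gamma$, not necessarily distinct, such that
\[
|\{j\leq m\mid t_j\xi\notin U\}|\leq\eps m,\quad\xi\in X.
\]
\end{lemma}
\begin{proof}
Choose a continuous function $0\leq\varphi\leq1_U$ that attains the value $1$.
Suppose that no convex combination of the functions $\varphi\circ t$, $t\in\Gamma$, exceeds $1-\eps$ everywhere.
By the Hahn--Banach theorem there is then a probability measure $\mu$ with $\mu(\varphi\circ t)\leq1-\eps$ for all $t$.
This is impossible on a boundary.
So such a convex combination exists, and we may take its weights to be rational.
\end{proof}

For $S\subseteq\{1,\dots,M\}$, let $1_S\in M_M(\mathbb C)$ be the corresponding diagonal projection.
The next lemma is a standard estimate of the kind that goes back to Kashin \cite{Kas}.

\begin{lemma}\label{lem:gauss}
Let $0<\beta\leq1/64$.
There is $\eps>0$ with the following property.
Whenever $M$ and $d=\beta M\geq4$ are integers, there is a matrix $V\in M_{M\times d}(\mathbb R)$ with $\|V\|^2\leq2M$ such that
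\[
\|1_SV\|^2\leq9d\quad\text{and}\quad V^*(1-1_S)V\geq\tfrac M4\cdot1_d
\]
for every $S\subseteq\{1,\dots,M\}$ with $|S|\leq\eps M$.
\end{lemma}
\begin{proof}
We use the following estimate \cite[Theorem II.13]{DS}.
For an $N\times d$ matrix with independent standard Gaussian entries and $t>0$, the largest singular value exceeds $\sqrt N+\sqrt d+t$ with probability at most $\exp(-t^2/2)$.
If $N\geq d$, then the smallest one is below $\sqrt N-\sqrt d-t$ with probability at most $\exp(-t^2/2)$.

Choose $0<\eps\leq\beta$ with $\eps\log(3/\eps)\leq\beta/4$.
There are at most $(3/\eps)^{\eps M}\leq\exp(d/4)$ sets $S$ with $|S|\leq\eps M$, and each has at most $d$ elements.
Let $V$ be an $M\times d$ Gaussian matrix, and take $t=\sqrt d\leq\sqrt M/8$.
Outside an event of probability at most $\exp(-d/4)+2\exp(-d/2)<1$, we have $\|1_SV\|\leq3\sqrt d$ for all these sets $S$, and all singular values of $V$ lie in $[\frac34\sqrt M,\frac54\sqrt M]$.
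For such a $V$ one has $\|V\|^2\leq2M$ and $V^*(1-1_S)V\geq\frac9{16}M-\frac9{64}M\geq\frac M4$.
\end{proof}

We come to the central step.
It requires nothing of $A$ beyond a unit.

\begin{proposition}\label{prop:core}
Let $\Gamma$ be non-amenable, let $\alpha:\Gamma\curvearrowright A$ be an action on a unital \cstar-algebra, and set $B=A\rtimes_r\Gamma$.
Let $e,e_0\in A_+$ satisfy $ee_0=e_0$.
Let $H\in M_n(B)_+$ be a matrix all of whose diagonal entries equal $e$, and let $L\geq1$ be an integer with
\[
288L\|H\|\leq n.
\]
Then there is $m\geq1$ such that every $\alpha$-invariant element $x\in\Cu(A)$ with $mx\leq[e_0]$ satisfies $Lmx\leq[H]$ in $\Cu(B)$.
\end{proposition}
\begin{proof}
We may replace $H$ by the $rn\times rn$ matrix consisting of $r^2$ copies of $H$.
This multiplies $n$ and $\|H\|$ by $r$, and changes neither the diagonal entries nor the Cuntz class.
So we assume $n\geq64L$.
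Let $\eps>0$ be given by Lemma~\ref{lem:gauss} for $\beta=L/n$.

\emph{Step 1: Choice of the group elements.}
Let $X$ be an infinite $\Gamma$-boundary, and let $\ell^\infty(X)$ be the algebra of all bounded functions on $X$.
We work in
\[
\tilde B=(A\otimes\ell^\infty(X))\rtimes_r\Gamma\supseteq B.
\]
In this algebra $\ell^\infty(X)$ commutes with $A$, and $\lambda_g1_U\lambda_g^*=1_{gU}$ for $U\subseteq X$.

Choose a finite set $F\subset\Gamma$ such that every entry $H_{k,l}$ is within $1/(32n)$ of $\sum_{g\in F}A\lambda_g$.
Since $X$ is infinite and Hausdorff, there are non-empty open sets $U_1,\dots,U_n\subseteq X$ with $U_k\cap gU_l=\emptyset$ for all $g\in F$ and $k\neq l$.
Then $1_{U_k}a\lambda_g1_{U_l}=0$ for such $g,k,l$ and all $a\in A$.
Hence
\begin{equation}\label{eq:separated}
\|1_{U_k}H_{k,l}1_{U_l}\|\leq\frac1{32n},\quad k\neq l.
\end{equation}
By Lemma~\ref{lem:boundary} there are $t_{k,j}\in\Gamma$, for $k\leq n$ and $j\leq m$, such that
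\[
|\{j\leq m\mid t_{k,j}\xi\notin U_k\}|\leq\eps m,\quad k\leq n,\ \xi\in X.
\]
By repeating elements we have arranged here that $m$ is independent of $k$ and that $m\geq4$.
We will show that this $m$ works.

Set $M=nm$ and $d=Lm=\beta M$, and index the rows and columns of $M\times M$ matrices by the pairs $(k,j)$.
Let $V$ be the matrix from Lemma~\ref{lem:gauss}.
Consider the diagonal projection
\[
P=\diag\big(1_{t_{k,j}^{-1}U_k}\big)_{k,j}\in M_M(\ell^\infty(X)).
\]
At each point of $X$, the value of $1-P$ is of the form $1_S$ with $|S|\leq\eps M$.
Therefore
\begin{equation}\label{eq:V}
\|V\|^2\leq2M,\qquad\|(1-P)V\|^2\leq9d,\qquad V^*PV\geq\tfrac M4\cdot1_d.
\end{equation}

\emph{Step 2: Orthogonal translates.}
Let $x\in\Cu(A)$ be invariant with $mx\leq[e_0]$, and let $x'\ll x$.
By \ref{C3} there are $b_0\in A_+$ and $\eta>0$ with $[b_0]\leq x$ and $x'\leq[(b_0-2\eta)_+]$.
Set $b=f_\eta(b_0)$, so that $x'\leq[(b-\frac12)_+]$.
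Since $x$ is invariant, we have $\bigoplus_{j=1}^m\alpha_{t_{k,j}}(b_0)\precsim e_0$ in $A$ for every $k$.
By \ref{C2} there are $w_{k,j}\in\overline{e_0A}$ with
\[
w_{k,j}^*w_{k,j'}=\delta_{j,j'}\,\alpha_{t_{k,j}}(b).
\]
In particular $ew_{k,j}=w_{k,j}$.
Define the rows
\[
q_k=\big(w_{k,1}\lambda_{t_{k,1}},\dots,w_{k,m}\lambda_{t_{k,m}}\big)\in M_{1\times m}(B).
\]
Let $P_k\in M_m(\ell^\infty(X))$ be the $k$-th diagonal block of $P$.
Then
\begin{equation}\label{eq:q}
q_k^*q_k=b\otimes1_m,\qquad eq_k=q_k,\qquad q_kP_k=1_{U_k}q_k.
\end{equation}
The last identity holds because $1_{U_k}$ commutes with each $w_{k,j}$.

Set $q=\diag(q_1,\dots,q_n)\in M_{n\times M}(B)$ and $Z=q^*Hq\in M_M(B)_+$.
As $q$ is a contraction, $\|Z\|\leq\|H\|$.
By \eqref{eq:q}, the $k$-th diagonal block of $PZP$ is
\[
P_kq_k^*eq_kP_k=bP_k.
\]
For $k\neq l$, the $(k,l)$-block of $PZP$ is $q_k^*1_{U_k}H_{k,l}1_{U_l}q_l$, which has norm at most $1/(32n)$ by \eqref{eq:separated}.
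It follows that
\begin{equation}\label{eq:PZP}
PZP\geq bP-\tfrac1{32}.
\end{equation}

\emph{Step 3: Averaging.}
We apply the inequality $(T-T')^*(T-T')\leq2T^*T+2T'^*T'$ to $T=Z^{1/2}V$ and $T'=Z^{1/2}(1-P)V$.
This gives
\[
V^*ZV\geq\tfrac12V^*PZPV-V^*(1-P)Z(1-P)V.
\]
The element $b$ commutes with the entries of $V^*PV$.
So \eqref{eq:V} and \eqref{eq:PZP} yield
\[
V^*ZV\ \geq\ \frac M8\,b\otimes1_d-\frac{2M}{64}-9d\|H\|\ \geq\ \frac M8\Big(b-\frac12\Big)\otimes1_d,
\]
where we used $9d\|H\|\leq9Lm\cdot n/(288L)=M/32$.
The two ends of this inequality belong to $M_d(B)$.
By \ref{C1}, we conclude over $B$ that
\[
(b-\tfrac12)_+\otimes1_d\precsim V^*ZV\precsim H.
\]
Thus $Lmx'\leq[H]$.
Taking the supremum over $x'\ll x$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $\Gamma$ be non-amenable, and let $\alpha:\Gamma\curvearrowright A$ be an action on a separable unital simple \cstar-algebra with a scale $s$.
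Suppose that $B=A\rtimes_r\Gamma$ is simple.
Let $\delta>0$, and let $z\in(B\otimes\CK)_+$ be a non-zero element with $d_\tau(z)\geq\delta$ for all $\tau\in T(B)$.
Then $s(\delta/2304)\leq[z]$ in $\Cu(B)$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:small} and \ref{S3}, there is an integer $N\geq576/\delta$ with $s(2/N)\leq[z]$.
By \ref{S1} and \ref{C3}, there are $c\in A_+$ and $\eps>0$ with
\[
[c]\leq s\big(\tfrac1N\big)\quad\text{and}\quad s\big(\tfrac1{2N}\big)\leq[(c-2\eps)_+]
\]
in $\Cu(A)$.
Set $e=f_\eps(c)$ and $e_0=(c-2\eps)_+$, so that $ee_0=e_0$.
Since $N[c]\leq[1_A]$, we have $\tau(e)\leq1/N$ for all $\tau\in T(B)$.

Set $C=\her(z)$.
As $c\oplus c\precsim z$, \ref{C2} provides columns $v_1,v_2\in(B\otimes\CK)(1\otimes e_{1,1})$ with $v_i^*v_j=\delta_{i,j}e$ and $v_iv_i^*\in C$.
The elements $f=v_1v_1^*$ and $w=v_2v_1^*$ belong to $C$, and they satisfy $w^*w=f^2$ and $fw=0$.
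Since $C$ is a full hereditary subalgebra of $B\otimes\CK$, every tracial state on $C$ has the form $\sigma=d_\tau(z)^{-1}\tau|_C$ for some $\tau\in T(B)$ with $d_\tau(z)<\infty$.
For such a state,
\[
\sigma(f)=\frac{\tau(e)}{d_\tau(z)}\leq\frac1{N\delta}.
\]
By Lemma~\ref{lem:dixmier}, there are unitaries $u_1,\dots,u_n\in1+C$ with $\|\sum_ku_kfu_k^*\|\leq2n/(N\delta)$.

Consider the Gram matrix
\[
H=\big(v_1^*u_k^*u_lv_1\big)_{k,l}\in M_n(B)_+.
\]
Its diagonal entries equal $e$.
It has the same norm and the same Cuntz class as $\sum_ku_kfu_k^*\in C$.
Hence $H\precsim z$ and $\|H\|\leq2n/(N\delta)$.
The integer $L=\lfloor N\delta/576\rfloor$ satisfies $L\geq N\delta/1152$ and $288L\|H\|\leq n$.

Let $m$ be given by Proposition~\ref{prop:core}.
The element $x=s(1/(2Nm))$ is invariant, and $mx=s(1/(2N))\leq[e_0]$.
Therefore
\[
s\Big(\frac\delta{2304}\Big)\leq s\Big(\frac L{2N}\Big)=Lmx\leq[H]\leq[z].\qedhere
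\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The algebra $B$ has a tracial state if and only if $A$ has an invariant one.
Suppose that this is the case, and let $\delta>0$.
By \ref{C3} there is a non-zero $h\in A_+$ with $[h]\leq s(\delta/2304)$.
By Theorem~\ref{thm:lower}, this element is as required in Proposition~\ref{prop:greedy}.
So $B$ has strict comparison by traces.
By Theorem~\ref{thm:known}, it is pure and has stable rank one.

Suppose now that $T(B)=\emptyset$.
Then Theorem~\ref{thm:lower} gives $s(t)\leq[z]$ for all $t>0$ and all non-zero $z\in B_+$.
Since $B$ is simple and $s(1)\neq0$, we have $[1_B]\leq k\,s(1)=s(k)$ for some $k\geq1$.
Hence $1_B\precsim z$ for all non-zero $z\in B_+$.
So $B$ is purely infinite, and in particular pure.
\end{proof}

\begin{remark}
For readers familiar with the literature, we record where the ingredients come from.
\begin{itemize}[leftmargin=*]
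\item Lemma~\ref{lem:excision} follows the use of excision in \cite[Section 3]{MS12} and \cite[Sections 3--4]{Sza21}, including the separate treatment of the subgroup $\Lambda$. For outer actions, Corollary~\ref{cor:small} goes back to \cite{Kis}.
\item The element $qV$ in Proposition~\ref{prop:core} is the counterpart of the F{\o}lner sum of orthogonal translates in \cite{MS14,Sato,Sza21}.
\item Deriving comparison from a trace inequality by means of Gaussian matrices is an idea of Haagerup--Thorbj{\o}rnsen \cite{HT}. Their estimates have operator coefficients and require exactness, whereas Lemma~\ref{lem:gauss} is only applied pointwise on $X$.
\item The splitting $V=PV+(1-P)V$ is inspired by Ozawa's use of boundary projections \cite{Oza}, which relies on extreme proximality or on a combinatorial substitute for it. Here an arbitrary non-trivial boundary suffices.
\end{itemize}
\end{remark}

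\section{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Classifiable algebras are pure \cite{Ror,Win}.
So for non-amenable $\Gamma$, the claim follows from Theorem~\ref{thm:A} and Proposition~\ref{prop:scales}(i).
Suppose that $\Gamma$ is amenable and $A$ is classifiable.
Then the action is equivariantly $\CZ$-stable, by \cite{OAI} if $A$ is stably finite and by \cite[Theorem 3.4]{Sza18} if $A$ is purely infinite.
Thus $A\rtimes_r\Gamma$ is simple, nuclear and $\CZ$-stable, and the claim follows from \cite{Ror,Win}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Combine Theorem~\ref{thm:A} with Proposition~\ref{prop:scales}(ii) and Remark~\ref{rem:villadsen}.
\end{proof}

Theorem~\ref{thm:known}(iii) adds the following.

\begin{corollary}
In the situation of Theorem~\ref{thm:A}, Corollary~\ref{cor:B} or Corollary~\ref{cor:C}, the crossed product is selfless whenever it has a unique tracial state.
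\end{corollary}

We finish with the counterexample.
It is based on the ghost projection of an expander, as in the work of Higson--Lafforgue--Skandalis \cite{HLS}.
We need Osajda's theorem \cite{Osa} that there is a finitely generated group whose Cayley graph contains an isometric copy of each member of an expander sequence.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $Q$ be such a group, with finite symmetric generating set $S\not\ni1$.
We use the Cayley graph with edges $\{g,sg\}$ for $s\in S$, on which right translations act isometrically.
After translating the copies, we obtain finite sets $Y_n\subset Q$ with $|Y_n|\to\infty$ and $\operatorname{dist}(Y_n,Y_{n'})\geq n+n'$ for $n\neq n'$.
They span connected subgraphs whose Laplacians have spectrum in $\{0\}\cup[c,\infty)$ for a common $c\in(0,1]$.
Set $Y=\bigcup_nY_n$.

Let $\alpha$ be the Bernoulli shift of $Q$ on $A=\CZ^{\otimes Q}\cong\CZ$.
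Let the wreath product $\Gamma=(\mathbb Z/2\mathbb Z)\wr Q$ act on $A$ through its quotient $Q$.
With $\Omega=\{0,1\}^Q$ we have
\[
B:=A\rtimes_r\Gamma\cong(C(\Omega)\otimes A)\rtimes_rQ.
\]
Let $\chi\in C(\Omega)$ be the coordinate function at the neutral element.
Choose $\omega\in\Omega$ with $\chi(g\omega)=1_Y(g)$ for all $g\in Q$, and represent $A$ unitally on a Hilbert space $\mathcal H$.
We obtain a regular representation $\pi$ of $B$ on $\ell^2(Q)\otimes\mathcal H$, given by
\[
\big(\pi((\varphi\otimes a)\lambda_q)\xi\big)(g)=\varphi(g\omega)\,\alpha_{g^{-1}}(a)\,\xi(q^{-1}g).
\]
The self-adjoint element
\[
\Delta=1-\chi+\sum_{s\in S}\big(\chi\lambda_s\chi\lambda_s^*-\chi\lambda_s\chi\big)\in B
\]
acts as the graph Laplacian on $\ell^2(Y)\otimes\mathcal H$, and as the identity on the orthogonal complement.
Let $f\geq0$ be a continuous function on $\mathbb R$ with $f(0)=1$ that vanishes on $[c,\infty)$, and set $h=f(\Delta)\in B_+$.
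Then
\[
P:=\pi(h)=\sum_nP_n\otimes1_{\mathcal H},
\]
where $P_n$ is the rank one projection onto the constant functions on $Y_n$.
The set $I=\pi(B)\cap(\CK(\ell^2(Q))\otimes\mathcal B(\mathcal H))$ is an ideal in $\pi(B)$, and $P\notin I$.

We claim that $P\pi(B)P$ is commutative modulo $I$.
Let $b=(\varphi\otimes a)\lambda_q$, where $a\in\CZ^{\otimes E}$ for a finite set $E\subset Q$.
Only finitely many pairs $n\neq n'$ satisfy $Y_n\cap qY_{n'}\neq\emptyset$.
So up to finitely many blocks, $P\pi(b)P$ equals $\sum_nP_n\otimes T_n(b)$, where
\[
T_n(b)=\frac1{|Y_n|}\sum_{g\in Y_n\cap qY_n}\varphi(g\omega)\,\alpha_{g^{-1}}(a).
\]
Let $b'=(\varphi'\otimes a')\lambda_{q'}$ be another such element, with $a'\in\CZ^{\otimes E'}$.
Then $\alpha_{g^{-1}}(a)$ commutes with $\alpha_{g'^{-1}}(a')$ unless $g'\in E'E^{-1}g$.
Hence
\[
\|[T_n(b),T_n(b')]\|\leq\frac{2\,|E|\,|E'|\,\|b\|\,\|b'\|}{|Y_n|}\longrightarrow0,
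\]
and so $[P\pi(b)P,P\pi(b')P]\in I$.
Elements of this form span a dense subspace of $B$, and the claim follows.

Choose an irreducible representation of $\pi(B)/I$ that does not vanish on $P+I$.
Since the corner of $P+I$ is commutative, this projection is mapped to a projection of rank one.
We thus have a representation $\rho$ of $B$ for which $\rho(h)$ is a rank one projection.
The rank under $\rho$ defines an additive order-preserving map $r:\Cu(B)\to\{0,1,2,\dots,\infty\}$ with $r([h])=r([(h-\frac12)_+])=1$.
If $\Cu(B)$ were almost divisible, there would be $y\in\Cu(B)$ with $2y\leq[h]$ and $[(h-\frac12)_+]\leq3y$.
This would give $2r(y)\leq1\leq3r(y)$, which is impossible.
So $B$ is not pure.
\end{proof}

\end{document}
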